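\documentclass[12pt]{amsart}

\usepackage{amsfonts,amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[a4paper,margin=2.5cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\nh}{\nabla_{\!H}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Regular hypersurfaces without Lipschitz parametrizations]{Regular hypersurfaces without Lipschitz parametrizations in Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

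\begin{abstract}
We prove that every noncommutative Carnot group contains an intrinsically regular hypersurface that meets every Lipschitz image of a subset of a vertical hyperplane in a set of zero surface measure. In particular, rectifiability in the sense of Franchi, Serapioni and Serra Cassano does not imply rectifiability in the sense of Pauls in any Heisenberg group, nor in the Engel group. In the first Heisenberg group, the surface measure of the example is concentrated on a set that is negligible for every rectifiable curve. In the higher Heisenberg groups, the example is a Euclidean $C^1$ hypersurface, and the proof tests the contact equation with oscillating divergence-free horizontal fields.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In Euclidean space one measures a submanifold by parametrizing it. In Carnot groups, where the subject goes back to Gromov \cite{Gro}, area formulas for submanifolds are obtained by blow-up, see for instance \cite{MV,Mag19,JNGV}. For the Engel group, Corni, Essebei and Magnani \cite{CEM} have recently shown that the blow-up at points of maximum degree requires only $C^1$ regularity. In all these results the submanifold resembles a homogeneous subgroup at small scales. A basic question remains: can the submanifold be \emph{parametrized} by such subgroups, at least after cutting it into countably many pieces and discarding a null set?

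For hypersurfaces this is the question of whether the two standard notions of rectifiability agree. Let $\G$ be a Carnot group of homogeneous dimension $Q$. Franchi, Serapioni and Serra Cassano \cite{FSSC01,FSSC03} call a set rectifiable if $\cH^{Q-1}$-almost all of it is covered by countably many \emph{regular hypersurfaces}, that is, noncritical level sets of functions with continuous horizontal gradient. This is the notion that appears in the theory of sets of finite perimeter. Pauls \cite{Pau} follows Federer's definition instead, and covers the set by Lipschitz images of subsets of a model group. Euclidean models are not suitable in general \cite{AK}. In the Heisenberg group $\Hb^n$ the natural model is a vertical hyperplane.

Several results have pointed towards the equivalence of the two notions in $\Hb^n$. Cole and Pauls \cite{CP} proved that Euclidean $C^1$ surfaces of $\Hb^1$ are Pauls rectifiable. Antonelli and Le Donne \cite{ALD} proved the same for $C^\infty$ hypersurfaces of $\Hb^n$, $n\ge2$. Di Donato, F\"assler and Orponen \cite{DFO} extended this to all regular hypersurfaces of $\Hb^n$ with H\"older continuous horizontal normal. The general case is stated as an open problem in \cite{DFO}, and we are not aware of a later solution.

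The known negative results do not settle it. Bigolin and Vittone \cite{BV} found a regular surface of $\Hb^1$ with a point that has no bi-Lipschitz parametrized neighborhood, but this does not exclude parametrizations of measurable pieces. In \cite{ALD} there is a smooth purely unrectifiable hypersurface in a particular Carnot group of dimension eight. That example relies on uncountably many nonisomorphic tangent groups, whereas all vertical hyperplanes of $\Hb^n$ are isomorphic. Regular hypersurfaces can also be fractal for the Euclidean distance \cite{KSC,MM}, which is a different issue.

We show that the answer is negative in every Heisenberg group, and then in every noncommutative Carnot group. The main difficulty is that a parametrization is defined only on a measurable set, so it can use the holes of its domain to correct any single defect of the surface. We therefore place defects at infinitely many scales. They are small enough for the normal to be continuous, but the total cost of correcting them is infinite.

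Two different mechanisms are needed. In $\Hb^1$ we make the characteristic curves concentrate on sets of small area, see Section~\ref{sec:H1}. A perturbation of relative size $1/k$ changes the normal by only $1/k^2$, while a curve that resists the concentration must leave the surface for a proportion of time of order $1/k$. As a result, almost all of the surface is negligible for \emph{every} rectifiable curve (Theorem~\ref{thm:H1}). Perturbations adapted to the characteristics of the previous stage were used by Naor and Young \cite{NY}. Related pathologies of exact characteristics of Burgers type equations appear in \cite{ABC}. Here we must also control curves that meet the surface only in a Cantor set.

For $n\ge2$ the hypersurfaces of $\Hb^n$ contain many curves, and the obstruction is symplectic. In Section~\ref{sec:Hn} we consider a cylinder $\{x_1=\psi(x_2)\}$ with $\psi\in C^1(\R)$. An oscillation of $\psi'$ of size $\beta$ forces a parametrization to spend at least $\beta^{4/3}$, either in Dirichlet energy or in holes (Lemma~\ref{lem:onescale}). Since $4/3<2$, a martingale construction keeps $\psi'$ continuous while the total cost diverges. The idea of forcing a Lipschitz map to pay at each of many scales is familiar from \cite{BK,McM}, and $\psi'$ is in the spirit of Rudin's functions with infinite radial variation \cite{Rud}.

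Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\G$ be a noncommutative Carnot group of rank $m$ and homogeneous dimension $Q$. There is a nonempty regular hypersurface $\Sigma\subset\G$ such that
\begin{equation}\label{eq:main}
\cH^{Q-1}\big(\Sigma\cap f(A)\big)=0
\end{equation}
whenever $A$ is a subset of a homogeneous group $\M$ of homogeneous dimension $Q-1$, the map $f:A\to\G$ is Lipschitz, and at least one of the following conditions holds:
\begin{enumerate}
\item[(a)] the first layer of $\M$ has dimension at least $m-1$, as is the case when $\M$ is a vertical hyperplane of $\G$;
\item[(b)] $\M$ is a Carnot group;
\item[(c)] $f$ is bi-Lipschitz onto its image.
\end{enumerate}
If $\Hb^n$ is a graded quotient of $\G$ for some $n\ge2$, then $\Sigma$ can be chosen to be a Euclidean $C^1$ hypersurface without characteristic points.
\end{theorem}

The proof is given in Section~\ref{sec:proof}, where Theorem~\ref{thm:H1} and Theorem~\ref{thm:Hn} are combined with Lemma~\ref{lem:null}. A nonempty regular hypersurface has positive measure, and the area formula of \cite{JNGV} holds on it. Thus, on $\Sigma$, that formula cannot be obtained by a change of variables from the tangent groups. Theorem~\ref{thm:main} applies in particular to the Engel group, and it yields a characterization of Euclidean spaces, with the terminology of Definition~\ref{def:pauls}.

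\begin{corollary}\label{cor:char}
All regular hypersurfaces of a Carnot group are Pauls rectifiable if and only if the group is commutative. Every noncommutative Carnot group contains a set of finite perimeter whose essential boundary is not Pauls rectifiable.
\end{corollary}

In Heisenberg groups the conclusion extends to all codimensions in which regular submanifolds are defined as level sets \cite{FSSC07}.

\begin{corollary}\label{cor:codim}
Let $1\le k\le n$. There is a nonempty regular submanifold of codimension $k$ in $\Hb^n$ that meets every Lipschitz image of a subset of a vertical subgroup of codimension $k$ in an $\cH^{2n+2-k}$-negligible set. If $k<n$, it can be chosen of class $C^1$ in the Euclidean sense.
\end{corollary}

For hypersurfaces of $\Hb^n$ the regularity of the examples is essentially the best possible. By \cite{DFO} the horizontal normal cannot be H\"older continuous with any exponent, and by \cite{CP} there is no Euclidean $C^1$ example when $n=1$. We do not determine the exact modulus of continuity of the normal at which rectifiability is lost.

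\section{Preliminaries}

We collect standard material on groups, on hypersurfaces, and on intrinsic graphs. The letter $C$ denotes constants that may change from line to line.

\subsection{Basic facts on homogeneous groups}

A \emph{homogeneous group} $\M$ is a simply connected nilpotent Lie group with graded Lie algebra $H_1\oplus\cdots\oplus H_s$, equipped with the associated dilations $\delta_r$ and with a left invariant distance $d$ that is homogeneous under them. Any two such distances are bi-Lipschitz equivalent, so the choice does not affect our statements. We write $\|p\|=d(e,p)$. If $N=\sum_j j\dim H_j$ is the homogeneous dimension, then $\cH^N$ is a left and right Haar measure, which we denote by $|\cdot|$. We identify the Lie algebra with the left invariant vector fields, write $e^T=\exp T$, and fix a scalar product on $H_1$. We refer to \cite{FS} for these notions.

If $H_1$ generates the Lie algebra, then $\M$ is a \emph{Carnot group} of rank $\dim H_1$, and we use the Carnot--Carath\'eodory distance. We denote by $p^1\in H_1$ the first-layer component of $p$. The distance is geodesic, so a Lipschitz map from a subset of $\R$ extends to a Lipschitz curve $c$. Such a curve is horizontal, and its metric speed is $|(c^1)'|$ almost everywhere. For $p$ in a bounded set we have
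\begin{equation}\label{eq:conj}
\|pqp^{-1}\|\le C\|q\|^{1/s}\qquad\text{if }\|q\|\le1 .
\end{equation}

Let $u$ be a Lipschitz map from a homogeneous group $\M$ to $\R^l$, and let $T\in H_1$. The derivative $Tu$ along the lines $t\mapsto pe^{tT}$ exists almost everywhere and coincides with the distributional derivative. We thus obtain a bounded field of linear maps $\nh u(p):H_1\to\R^l$. If $A\subset\M$ is measurable and $f$ is a Lipschitz map from $A$ to a Carnot group, we set $\nh f=\nh u$, where $u$ is any Lipschitz extension of $f^1$. Almost everywhere on $A$, this does not depend on the extension.

A \emph{horizontal cycle} is a vector field $\bv=\sum_i v_iT_i$, with $T_i\in H_1$ and $v_i\in C_c^\infty(\M)$, such that $\sum_iT_iv_i=0$. For locally Lipschitz functions $g$ and $h$ it satisfies
\begin{equation}\label{eq:parts}
\int\bv g=0,\qquad \int g\,\bv h=-\int h\,\bv g .
\end{equation}

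\subsection{Regular hypersurfaces and rectifiability}\label{sec:reg}

Let $\G$ be a Carnot group with layers $V_1,V_2,\dots$, rank $m$ and homogeneous dimension $Q$. A \emph{vertical hyperplane} is a homogeneous subgroup whose Lie algebra is the sum of $V_2\oplus V_3\oplus\cdots$ and of a hyperplane of $V_1$.

A continuous function $u$ is of class $C^1_H$ if its horizontal derivatives are continuous. In this case, locally uniformly,
\begin{equation}\label{eq:taylor}
u(q)-u(p)=\nh u(p)\big((p^{-1}q)^1\big)+o(d(p,q)).
\end{equation}
A \emph{regular hypersurface} is a set $\Sigma$ that is locally the zero set of a $C^1_H$ function $u$ with $\nh u\ne0$. Regular submanifolds of codimension $k$ are defined in the same way, with $u$ taking values in $\R^k$ and $\nh u$ surjective.

We use the following facts about regular hypersurfaces, see \cite{FSSC03,FrS,JNGV}. The measure $\cH^{Q-1}$ on $\Sigma$ is locally Ahlfors $(Q-1)$-regular. For every $p\in\Sigma$, the sets $\delta_{1/r}(p^{-1}\Sigma)$ converge to a vertical hyperplane in the local Hausdorff sense as $r\to0$. Near $p$, the set $\{u>0\}$ has finite perimeter and its essential boundary is $\Sigma$.

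\begin{definition}\label{def:pauls}
A set $S\subset\G$ is \emph{Pauls rectifiable} if $\cH^{Q-1}$-almost all of it is covered by countably many sets $f_i(A_i)$, where $f_i$ is Lipschitz and $A_i$ is a subset either of a vertical hyperplane of $\G$ or of a Carnot group of homogeneous dimension $Q-1$.
\end{definition}

This includes the models of \cite{CP,DFO} as well as the Carnot models of \cite{Pau,ALD}.

\subsection{Heisenberg groups and intrinsic graphs}

We realize $\Hb^n$ as $\R^n\times\R^n\times\R$ with the product
\[
(x,y,z)(x',y',z')=(x+x',\,y+y',\,z+z'+x\cdot y').
\]
The horizontal fields are $X_j=\partial_{x_j}$ and $Y_j=\partial_{y_j}+x_j\partial_z$. The distance between $(x,y,z)$ and $(x',y',z')$ is comparable to
\begin{equation}\label{eq:dist}
|x'-x|+|y'-y|+|z'-z-x\cdot(y'-y)|^{1/2}.
\end{equation}

For $n=1$, the \emph{intrinsic graph} of a function $\phi$ on an open set $\Omega\subset\R^2$ is the set of points $(\phi(y,z),y,z)$ with $(y,z)\in\Omega$. The next result is contained in \cite[Theorems 1.2 and 1.3]{ASCV}, up to a change of coordinates.

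\begin{theorem}\label{thm:ASCV}
Let $\phi_k\in C^\infty(\Omega)$. Suppose that $\phi_k\to\phi$ uniformly and that $\partial_y\phi_k+\phi_k\partial_z\phi_k$ converges uniformly. Then the intrinsic graph of $\phi$ is a regular surface, whose local defining functions satisfy $X_1u\neq0$. A subset of the graph is $\cH^3$-negligible if and only if its projection to $\Omega$ has zero area.
\end{theorem}

For such a function $\phi$, formulas \eqref{eq:taylor} and \eqref{eq:dist} show that each point of $\Omega$ has a convex neighborhood in which
\begin{equation}\label{eq:ilip}
|\phi(y',z')-\phi(y,z)|\le C\big(|y'-y|+|z'-z-\phi(y,z)(y'-y)|^{1/2}\big).
\end{equation}

\section{Some general results for Lipschitz maps on homogeneous groups}

This section contains three tools. The first one reduces \eqref{eq:main} to a bound on the rank of the horizontal differential. It is of a standard type, but its domain need not be a Carnot group, so we prove it in Section~\ref{sec:app}.

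\begin{lemma}\label{lem:null}
Let $\M$ be a homogeneous group of homogeneous dimension $N$, let $A\subset\M$ be compact, and let $f$ be a Lipschitz map from $A$ to a Carnot group. If $\nh f$ has a nontrivial kernel almost everywhere on $A$, then $\cH^N(f(A))=0$.
\end{lemma}

The second tool is a weak form of the contact equation. The error depends on the distance from $A$, so that small holes of $A$ count much less than their measure.

\begin{lemma}\label{lem:cycle}
Let $\M$ be a Carnot group, let $A\subset\M$ be compact and nonempty, and set $d_A=d(\cdot,A)$. Let $f=(x,y,z):A\to\Hb^n$ be Lipschitz, and extend $x$ and $y$ to Lipschitz maps $\M\to\R^n$. There is a constant $C$ such that every horizontal cycle $\bv$ satisfies
\[
\Big|\int x\cdot\bv y\,\Big|\le C\int|\bv|\,d_A .
\]
\end{lemma}

\begin{proof}
For $a\in A$ and $q\in\M$ put $Z_a(q)=z(a)+x(a)\cdot(y(q)-y(a))$. Then
\[
Z_a(q)-Z_{b}(q)=\big[z(a)-z(b)-x(b)\cdot(y(a)-y(b))\big]+(x(a)-x(b))\cdot(y(q)-y(a)).
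\]
By \eqref{eq:dist} there is $C_0>0$ with $|Z_a(q)-Z_b(q)|\le C_0\big(d(q,a)^2+d(q,b)^2\big)$. We define the locally Lipschitz function
\[
\bar z(q)=\min_{a\in A}\big[Z_a(q)+2C_0\,d(q,a)^2\big].
\]
Let $a$ be a minimizer at $q$. Comparing it with a point of $A$ nearest to $q$, we get $d(q,a)^2\le3d_A(q)^2$. For a unit vector $T\in H_1$ and $t\in\R$ we have
\[
\bar z(qe^{tT})-\bar z(q)\le x(a)\cdot\big(y(qe^{tT})-y(q)\big)+2C_0\big(2|t|\,d(q,a)+t^2\big).
\]
Letting $t\to0$ from both sides gives $|T\bar z(q)-x(a)\cdot Ty(q)|\le4C_0\,d(q,a)$ wherever the derivatives exist. Since $|x(a)-x(q)|\le Cd_A(q)$, we obtain $|T\bar z-x\cdot Ty|\le Cd_A$ almost everywhere. The claim follows from $\int\bv\bar z=0$.
\end{proof}

The third tool distributes the Dirichlet energy of a map among the scales.

\begin{lemma}\label{lem:smooth}
Let $\M$ be a Carnot group of step $s$, let $u:\M\to\R^l$ be $L$-Lipschitz with compact support, and let $A\subset\M$ be bounded. There are smooth $L$-Lipschitz maps $u_t$, $t>0$, and a constant $C$ such that
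\begin{enumerate}
\item[(i)] $\|u_t-u\|_\infty\le Ct^{1/(2s)}$;
\item[(ii)] $|\nh u_t(q)-\nh u_t(p)|\le Ct^{-1/2}d(p,q)^{1/s}$ if $p\in A$ and $d(p,q)\le1$;
\item[(iii)] $\nh u_t\to\nh u$ almost everywhere as $t\to0$;
\item[(iv)] $\sum_k\|\nh u_{t_{k+1}}-\nh u_{t_k}\|_{2}^2\le\|\nh u\|_2^2$ for every decreasing sequence $(t_k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K_t$ be the heat kernel of $\M$, see \cite[Chapter 1]{FS}. It is a nonnegative Schwartz function with integral one. It is invariant under inversion, and it satisfies $K_t*K_{t'}=K_{t+t'}$ and $K_t=t^{-N/2}K_1\circ\delta_{1/\sqrt t}$. We set
\[
u_t(p)=(K_t*u)(p)=\int K_t(q)\,u(q^{-1}p)\,dq .
\]
This is an average of left translates of $u$. Hence it is $L$-Lipschitz and $\nh u_t=K_t*\nh u$. Property (iii) is the almost everywhere convergence of approximate identities.

By \eqref{eq:conj} and the compactness of the support, $|u(q^{-1}p)-u(p)|\le C\|q\|^{1/s}$ for all $p$ and $q$, which gives (i). Scaling yields $\|K_t(w\,\cdot)-K_t\|_1\le Ct^{-1/2}\|w\|$. Taking $w=qp^{-1}$ and using \eqref{eq:conj}, we obtain (ii).

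Finally, the operators $g\mapsto K_t*g$ form a strongly continuous semigroup of self-adjoint contractions of $L^2$. Thus (iv) follows from the spectral theorem, because $\sum_k(e^{-t_{k+1}\mu}-e^{-t_k\mu})^2\le1$ for every $\mu\ge0$.
\end{proof}

\section{A surface in the first Heisenberg group}\label{sec:H1}

We construct a regular surface almost all of which is invisible to curves.

\begin{theorem}\label{thm:H1}
There are a nonempty regular surface $\Sigma_1\subset\Hb^1$ and a Borel set $\Gamma_1\subset\Sigma_1$, with $\cH^3(\Sigma_1\setminus\Gamma_1)=0$, such that $\Gamma_1$ meets every rectifiable curve in an $\cH^1$-negligible set. Moreover, if $A$ is a compact subset of a homogeneous group and $f:A\to\Gamma_1$ is Lipschitz, then $\nh f=0$ almost everywhere on $A$.
\end{theorem}

\subsection{Construction of the surface}

We define smooth functions $\phi_k$ on $[0,1]\times\R$ that are $2\pi$-periodic in the second variable $z$. We write
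\[
D_k=\partial_y+\phi_k\partial_z,\qquad w_k=D_k\phi_k,
\]
and we start from $\phi_0=0$ and $\rho_0=1$.

Suppose that $\phi_{k-1}$ is given. Let $\zeta_k(y,z)$ be the value at time $0$ of the solution of $z'=\phi_{k-1}(y,z)$ that passes through $(y,z)$. Then $\zeta_k$ is smooth, $\zeta_k-z$ is periodic, $\partial_z\zeta_k>0$ and $D_{k-1}\zeta_k=0$. For a large integer $N_k$ we set
\begin{equation}\label{eq:defphi}
\sigma_k=N_k\zeta_k,\qquad \rho_k=(\partial_z\sigma_k)^{-1/2},\qquad
\phi_k=\phi_{k-1}+\frac1k\,\rho_k\sin\sigma_k .
\end{equation}
Notice that $\rho_k$ is $N_k^{-1/2}$ times a smooth positive periodic function that does not depend on $N_k$. With $v=\phi_k-\phi_{k-1}$, the identities $D_{k-1}\sigma_k=0$ and $\partial_z\sigma_k=\rho_k^{-2}$ give
\[
w_k-w_{k-1}=D_{k-1}v+v\,\partial_z\phi_{k-1}+v\,\partial_zv
=\frac1{k^2}\sin\sigma_k\cos\sigma_k+O(N_k^{-1/2}).
\]
We may therefore choose $N_k$ so large that
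\begin{gather}
\|w_k-w_{k-1}\|_\infty\le k^{-2},\qquad \|\rho_k\|_{C^1}\le2^{-k},\qquad
\max\rho_k\le2^{-k}\min\rho_{k-1},\label{eq:choice1}\\
\Big|\int_0^1\!\!\int_0^{2\pi}\cos2\sigma_j\,\cos2\sigma_k\,dz\,dy\Big|\le2^{-k}
\qquad\text{for }1\le j<k.\label{eq:choice2}
\end{gather}
For \eqref{eq:choice2} we use the Riemann--Lebesgue lemma in the variable $\zeta_k$.

By \eqref{eq:choice1}, the sequence $w_k$ converges uniformly, and $\phi_k$ converges to a function $\phi$ with
\begin{equation}\label{eq:tail}
\|\phi-\phi_k\|_\infty\le2^{-k}\min\rho_k .
\end{equation}
By Theorem~\ref{thm:ASCV}, the intrinsic graph $\Sigma_1$ of $\phi$ over $(0,1)\times\R$ is a regular surface. We define
\[
S=\sum_{k=1}^\infty\frac{\sin^2\sigma_k}{k},\qquad
\Gamma_1=\{(x,y,z)\in\Sigma_1:\ S(y,z)=+\infty\}.
\]

\begin{lemma}\label{lem:full}
We have $\cH^3(\Sigma_1\setminus\Gamma_1)=0$.
\end{lemma}

\begin{proof}
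By \eqref{eq:choice2}, the sums $\sum_{k\le N}k^{-1}\cos2\sigma_k$ are bounded in $L^2([0,1]\times[0,2\pi])$. Since $2\sin^2\sigma_k=1-\cos2\sigma_k$ and $\sum1/k=\infty$, the partial sums of $S$ tend to $+\infty$ in measure. They are nondecreasing, so $S=+\infty$ almost everywhere. We conclude by Theorem~\ref{thm:ASCV}.
\end{proof}

\subsection{Fragments of curves in the surface}

Along curves the series $S$ behaves in the opposite way.

\begin{proposition}\label{prop:fragment}
Let $E\subset(0,1)$ be compact, and let
\[
\gamma(t)=\big(\phi(t,z(t)),\,t,\,z(t)\big),\qquad t\in E,
\]
be a Lipschitz map into $\Hb^1$. Suppose that the points $(t,z(t))$ lie in a convex set where \eqref{eq:ilip} holds. Then $S(t,z(t))<\infty$ for almost every $t\in E$.
\end{proposition}

\begin{proof}
By \eqref{eq:dist}, for $t,t'\in E$ we have
\begin{equation}\label{eq:frag}
|z(t')-z(t)-\phi(t,z(t))(t'-t)|\le C|t'-t|^2 .
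\end{equation}
Let $I$ be the convex hull of $E$. We call the components of $I\setminus E$ \emph{gaps}, and we extend $z$ affinely on each of them. The extension is Lipschitz on $I$. From now on all functions of $(y,z)$ are evaluated at $(t,z(t))$, and constants do not depend on $k$ or on the gap.

Put $\epsilon=z'-\phi$. By \eqref{eq:frag}, $\epsilon=0$ almost everywhere on $E$. On a gap $(a,b)$ of length $l$, formula \eqref{eq:frag} gives $|z'-\phi(a,z(a))|\le Cl$. Then \eqref{eq:ilip} gives $|\phi(t,z(t))-\phi(a,z(a))|\le Cl$. Hence
\begin{equation}\label{eq:egap}
|\epsilon|\le Cl\qquad\text{on }(a,b).
\end{equation}

Since $D_{k-1}\sigma_k=0$, we have
\[
\frac{d}{dt}\sigma_k=\frac{z'-\phi_{k-1}}{\rho_k^2}
=\frac{\epsilon+(\phi-\phi_k)+k^{-1}\rho_k\sin\sigma_k}{\rho_k^2}.
\]
Consider the Lipschitz function $\Phi_k=-\rho_k\cos\sigma_k$ on $I$. By \eqref{eq:choice1} we have $|d\rho_k/dt|\le C2^{-k}$. Together with \eqref{eq:tail}, this yields
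\begin{equation}\label{eq:lyap}
\Phi_k'=\frac{\sin^2\sigma_k}{k}+\frac{\epsilon\sin\sigma_k}{\rho_k}+O(2^{-k})
\qquad\text{almost everywhere on }I .
\end{equation}

We now bound the possible decrease of $\Phi_k$ across a gap $(a,b)$ of length $l$. Choose $k_0$ such that $|d\rho_k/dt|\le1/2$ for all $k\ge k_0$, and let $\varrho_k=\rho_k(a,z(a))$. If $l\le\varrho_k$, then $\rho_k\ge\varrho_k/2$ on the gap. We discard the nonnegative first term in \eqref{eq:lyap} and use \eqref{eq:egap}, obtaining
\[
\Phi_k(a)-\Phi_k(b)\le Cl^2/\varrho_k+C2^{-k}l .
\]
If $l>\varrho_k$, then $|\Phi_k|\le\rho_k$ gives $\Phi_k(a)-\Phi_k(b)\le2\varrho_k+C2^{-k}l$. In both cases
\[
\big(\Phi_k(a)-\Phi_k(b)\big)^+\le Cl\,\Big(\min\Big\{\frac{l}{\varrho_k},\frac{\varrho_k}{l}\Big\}+2^{-k}\Big).
\]
Since $\varrho_{k+1}\le\varrho_k/2$, the sum of the right-hand sides over $k\ge k_0$ is at most $Cl$.

Integrating \eqref{eq:lyap} over $E$, where $\epsilon=0$, we find
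\[
\frac1k\int_E\sin^2\sigma_k\,dt\le C2^{-k}+\int_E\Phi_k'\,dt
\le C2^{-k}+\sum_{\text{gaps }(a,b)}\big(\Phi_k(a)-\Phi_k(b)\big)^+ .
\]
The gaps have total length at most one. Summing over $k\ge k_0$, we conclude that $\int_ES\,dt<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:H1}]
Let $c=(x,y,z)$ be a Lipschitz curve in $\Hb^1$, and let $J=c^{-1}(\Gamma_1)$. We claim that $x'=y'=0$ almost everywhere on $J$.

Suppose that $y'\ne0$ on a subset of $J$ of positive measure. Then $y$ is bi-Lipschitz on some compact set $J'\subset J$ of positive measure. We may take $J'$ so small that the projection of $c(J')$ lies in a convex set where \eqref{eq:ilip} holds. The set $E=y(J')$ has positive measure, and $\gamma=c\circ(y|_{J'})^{-1}$ satisfies the hypotheses of Proposition~\ref{prop:fragment}. This is impossible, because $S=+\infty$ along $\gamma$. So $y'=0$ almost everywhere on $J$.

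If $u$ is a local defining function of $\Sigma_1$, then \eqref{eq:taylor} gives $x'X_1u+y'Y_1u=0$ almost everywhere on the corresponding part of $J$. Since $X_1u\ne0$, the claim follows.

Thus $c$ has zero metric speed almost everywhere on $J$, and $\cH^1(c(J))=0$. The last assertion of the theorem follows by applying the claim to Lipschitz extensions of the maps $t\mapsto f(pe^{tT})$, for $T$ in a basis of the first layer, and using Fubini's theorem. Lemma~\ref{lem:full} completes the proof.
\end{proof}

\section{A $C^1$ hypersurface in the higher Heisenberg groups}\label{sec:Hn}

Throughout this section $n\ge2$. The horizontal tangent spaces of a regular hypersurface of $\Hb^n$ have dimension $2n-1$. We construct a hypersurface for which Lipschitz maps almost never attain this rank.

\begin{theorem}\label{thm:Hn}
There is $\psi\in C^1(\R)$ such that
\[
\Sigma_n=\{(x,y,z)\in\Hb^n:\ x_1=\psi(x_2)\}
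\]
has the following property. If $A$ is a compact subset of a homogeneous group and $f:A\to\Sigma_n$ is Lipschitz, then $\nh f$ has rank at most $2n-2$ almost everywhere on $A$.
\end{theorem}

\subsection{Construction of the hypersurface}

Set $\lambda_k=k^{-1/4}$.

\begin{lemma}\label{lem:psi}
There are a periodic function $\psi\in C^1(\R)$, numbers $\ell_k>0$ with $\ell_1=1/2$ and $\ell_k\le\ell_{k-1}^{\,k}$, and closed sets $G_k\subset\R$, $k\ge2$, with the following properties.
\begin{enumerate}
\item[(i)] For almost every $t_0\in\R$ we have $\sum_{k:\,t_0\in G_k}1/k=\infty$.
\item[(ii)] For every $L\ge1$ there is $C$ such that, whenever $t_0\in G_k$, there are $\alpha,\kappa,\vartheta\in\R$ with $|\kappa|\le C$ and
\[
\Big|\frac{\psi(t_0+\ell_k\tau)-\alpha}{\ell_k}-\kappa\tau-\lambda_k^4\sin\Big(\frac{\tau}{\lambda_k}+\vartheta\Big)\Big|\le C\ell_k^{1/2}
\qquad\text{for }|\tau|\le L .
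\]
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a smooth function $\chi:\R\to[0,1]$ that equals $1$ on $[-1,1]$ and vanishes outside $(-2,2)$. We define smooth $2\pi$-periodic functions $\psi_k$, starting from $\psi_1=0$. The indices are grouped in the blocks $2^{j-1}<k\le2^j$, $j\ge1$. While working in the $j$-th block we write
\[
M_i=\psi_i'-\psi_{2^{j-1}}'\qquad\text{for }2^{j-1}\le i\le2^j .
\]
For $k$ in this block we set
\[
\chi_k=\chi(2^{j/8}M_{k-1}),\qquad
\psi_k(t)=\psi_{k-1}(t)+\frac{\ell_k}{k}\,\chi_k(t)\sin\frac{t}{\lambda_k\ell_k}.
\]
Here $\ell_k\le\ell_{k-1}^{\,k}$ is chosen so that $(\lambda_k\ell_k)^{-1}$ is an integer and
\begin{equation}\label{eq:choice3}
\|\psi_{k-1}''\|_\infty+\|M_{k-1}'\|_\infty+\|\chi_k'\|_\infty\le\ell_k^{-1/2}.
\end{equation}
In particular $\ell_k\le2^{-k}$. We let $G_k=\{\chi_k=1\}$.

By \eqref{eq:choice3} we have $|M_k-M_{k-1}|\le2k^{-3/4}$. Moreover $M_k=M_{k-1}$ at the points where $|M_{k-1}|\ge2\cdot2^{-j/8}$. By induction, $\|M_k\|_\infty\le C2^{-j/8}$ throughout the block. These bounds are summable in $j$, so $\psi_k$ converges in $C^1$ to a function $\psi$.

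Let $\langle\cdot\rangle$ denote the mean over a period. An integration by parts and \eqref{eq:choice3} give
\[
\big|\langle M_{k-1}(M_k-M_{k-1})\rangle\big|
=\big|\langle M_{k-1}'(\psi_k-\psi_{k-1})\rangle\big|\le\ell_k^{1/2}/k\le k^{-3/2}.
\]
Hence $\langle M_k^2\rangle\le\langle M_{k-1}^2\rangle+6k^{-3/2}$, and therefore $\langle M_k^2\rangle\le C2^{-j/2}$ in the $j$-th block. By Chebyshev's inequality, $[0,2\pi]\setminus G_k$ has measure at most $C2^{-j/4}$. It follows that
\[
\sum_k\frac1k\,\big|[0,2\pi]\setminus G_k\big|\le C\sum_j2^{-j/4}<\infty .
\]
Thus $\sum_{k:\,t_0\notin G_k}1/k<\infty$ for almost every $t_0$, which proves (i).

For (ii), take $\alpha=\psi_{k-1}(t_0)$, $\kappa=\psi_{k-1}'(t_0)$ and $\vartheta=t_0/(\lambda_k\ell_k)$. For $|\tau|\le L$, formula \eqref{eq:choice3} gives
\[
\psi_{k-1}(t_0+\ell_k\tau)=\alpha+\kappa\ell_k\tau+O(\ell_k^{3/2}),\qquad
\chi_k(t_0+\ell_k\tau)=1+O(\ell_k^{1/2}).
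\]
Since $\|\psi-\psi_k\|_\infty\le2\ell_{k+1}\le2\ell_k^2$ and $\lambda_k^4=1/k$, the estimate follows.
\end{proof}

\subsection{The estimate at a single scale}

Let $\M$ be a Carnot group of step $s$, with open unit ball $B$. Given $0<\lambda\le1$, $\vartheta\in\R$, and a Lipschitz map
\[
u=(x_2,\dots,x_n,y_1,\dots,y_n):B\to\R^{2n-1},
\]
we define
\begin{equation}\label{eq:defA}
\cA(u,\bv)=\int_B\Big(\lambda^4\sin\Big(\frac{x_2}{\lambda}+\vartheta\Big)\,\bv y_1+\sum_{j=2}^nx_j\,\bv y_j\Big).
\end{equation}
Let $\cA(u)$ be the supremum of $|\cA(u,\bv)|$ over the horizontal cycles $\bv$ supported in $B$ with $\|\bv\|_\infty\le1$. This quantity measures the failure of the contact equation for a map into the cylinder $\{x_1=\lambda^4\sin(x_2/\lambda+\vartheta)\}$. The slope of the cylinder is of order $\lambda^3$, so one might expect a cost of order $\lambda^6$ in Dirichlet energy. The next lemma shows that the cost is much larger.

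\begin{lemma}\label{lem:onescale}
For every $L\ge1$ there is $c=c(\M,n,L)>0$ with the following property. If $0<\lambda\le c$ and $P:H_1\to\R^{2n-1}$ is a linear map having a right inverse of norm at most $L$, then
\[
\cA(u)+\int_B|\nh u-P|^2\ge c\lambda^4
\]
for all $u$ and $\vartheta$ as above.
\end{lemma}

\begin{proof}
All constants in this proof depend only on $\M$, $n$ and $L$. We write $\int_B|\nh u-P|^2=\epsilon^2\lambda^4$, and we may assume that $\epsilon\le1$. Let $u^0(q)=P(q^1)+\text{const}$ have the same mean as $u$ on $B$, and put $\tilde u=u-u^0$. We denote the components of these maps by $x_j^0,y_j^0$ and $\tilde x_j,\tilde y_j$. The Poincar\'e inequality on $B$, see \cite{Jer}, gives
\begin{equation}\label{eq:poinc}
\|\tilde u\|_{L^2(B)}+\|\nh\tilde u\|_{L^2(B)}\le C\epsilon\lambda^2 .
\end{equation}

Choose $T,U\in H_1$ of norm at most $L$ such that $PT$ is the unit vector of the coordinate $y_1$ and $PU$ is the unit vector of the coordinate $x_2$. Define
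\[
\xi=\frac{x_2^0}{\lambda}+\vartheta,\qquad T_0=T,\qquad T_{i+1}=[T_i,U].
\]
Then $U\xi=1/\lambda$. We also have $T_i\xi=0$ for all $i\ge0$, since $T\xi=0$ and $\xi$ depends only on the first layer. Finally, $T_i=0$ for $i\ge s$.

\emph{The test field.} Fix $\eta\in C_c^\infty(B)$ with $\int\eta=1$, let $\mu=4s$, and set
\[
h=\lambda^\mu\eta\sin\xi,\qquad a=U^\mu h,\qquad
g=-\sum_{i=0}^{s-1}\binom{\mu}{i}U^{\mu-2-i}\,T_ih .
\]
The commutation rule $TU^\mu=\sum_i\binom\mu iU^{\mu-i}T_i$ shows that $Ta=-U^2g$. Therefore
\[
\bv=a\,T+(Ug)\,U
\]
is a horizontal cycle supported in $B$. We have $T_ih=\lambda^\mu(T_i\eta)\sin\xi$, and each derivative along $U$ costs at most a factor $C/\lambda$. Since $\mu$ is a multiple of four, the Leibniz rule gives
\begin{equation}\label{eq:testsize}
|a-\eta\sin\xi|\le C\lambda,\qquad |g|\le C\lambda^2,\qquad |Ug|\le C\lambda .
\end{equation}
In particular $\|\bv\|_\infty\le C$. By the choice of $T$ and $U$,
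\[
\bv y_1^0=a,\qquad \bv x_2^0=Ug,
\]
and $\bv$ annihilates all the other components of $u^0$.

\emph{The terms with $j\ge2$.} Using \eqref{eq:parts} and one more integration by parts, we get
\[
\sum_{j=2}^n\int x_j\,\bv y_j
=\sum_{j=2}^n\int\tilde x_j\,\bv\tilde y_j-\sum_{j=2}^n\int\tilde y_j\,\bv x_j^0
=\sum_{j=2}^n\int\tilde x_j\,\bv\tilde y_j+\int g\,U\tilde y_2 .
\]
By \eqref{eq:poinc} and \eqref{eq:testsize}, the absolute value of this expression is at most $C\epsilon^2\lambda^4+C\epsilon\lambda^4$.

\emph{The oscillating term.} We have $x_2/\lambda+\vartheta=\xi+\tilde x_2/\lambda$ and $\bv y_1=a+\bv\tilde y_1$. Again by \eqref{eq:poinc} and \eqref{eq:testsize},
\[
\int\sin\Big(\frac{x_2}\lambda+\vartheta\Big)\bv y_1=\int\eta\sin^2\xi+O(\lambda)=\frac12+O(\lambda).
\]
The last equality holds because $\int\eta\cos2\xi=-\frac\lambda2\int(U\eta)\sin2\xi$.

Altogether,
\[
C\cA(u)\ge\cA(u,\bv)\ge\lambda^4\Big(\frac12-C\lambda-C\epsilon\Big).
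\]
If $\lambda\le1/(8C)$, then either $\epsilon\ge1/(8C)$ or $\cA(u)\ge\lambda^4/(4C)$. This proves the lemma.
\end{proof}

\subsection{Summation over the scales}

\begin{proof}[Proof of Theorem~\ref{thm:Hn}]
Let $\psi$, $\ell_k$ and $G_k$ be given by Lemma~\ref{lem:psi}. Let $A$ be a nonempty compact subset of a homogeneous group $\M$, and let $f=(x,y,z):A\to\Sigma_n$ be Lipschitz. We extend $u=(x_2,\dots,x_n,y_1,\dots,y_n)$ to a compactly supported Lipschitz map on $\M$, and we extend $x_1$ by the formula $x_1=\psi(x_2)$. Then $\nh f$ and $\nh u$ have the same rank almost everywhere on $A$. So we must show that the set $A'\subset A$ where $\nh u$ is surjective has measure zero.

It is enough to treat the case in which $\M$ is a Carnot group. Indeed, $\exp H_1$ generates a Carnot subgroup $\M_1$, and the inclusion of $\M_1$ into $\M$ is Lipschitz. We can apply the Carnot case to the maps $q\mapsto f(pq)$, $q\in\M_1$, and conclude by Fubini's theorem. From now on $\M$ is a Carnot group of step $s$ and homogeneous dimension $N$, and we suppose by contradiction that $|A'|>0$.

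\emph{Step 1: the choice of a point.} Let $u^k$ be the map $u_t$ of Lemma~\ref{lem:smooth} with $t=\ell_k^{1/s}$. Since $\ell_{k+1}\le\ell_k^{k+1}$, for all large $k$ we have
\begin{equation}\label{eq:approx}
\|u^{k+1}-u\|_\infty\le C\ell_k^2,\qquad
|\nh u^k-\nh u^k(p)|\le C\ell_k^{1/(2s)}\quad\text{on }B(p,\ell_k),\ p\in A .
\end{equation}
For $p\in A$ define
\[
e_k(p)=\frac1{|B(p,\ell_k)|}\int_{B(p,\ell_k)}\Big(|\nh u^{k+1}-\nh u^k|^2+\frac{d_A}{\ell_k}\Big).
\]
By Fubini's theorem, Lemma~\ref{lem:smooth}(iv), and $\ell_{k+1}\le\ell_k/2$,
\[
\sum_k\int_Ae_k\le\|\nh u\|_2^2+\sum_k\int_{\{d_A<\ell_k\}}\frac{d_A}{\ell_k}
\le\|\nh u\|_2^2+2\,|\{d_A<1\}|<\infty .
\]
The derivative of a Lipschitz function on $\R$ vanishes almost everywhere on the preimage of a null set. Applying this along horizontal lines, and recalling that $\nh x_2\ne0$ on $A'$, we see that $x_2|_{A'}$ pulls back null sets to null sets. Hence, by Lemma~\ref{lem:psi}(i) and Lemma~\ref{lem:smooth}(iii), there is $p\in A'$ such that
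\begin{equation}\label{eq:goodp}
\sum_ke_k(p)<\infty,\qquad \nh u^k(p)\to\nh u(p),\qquad \sum_{k:\,x_2(p)\in G_k}\frac1k=\infty .
\end{equation}
In the rest of the proof the constants may depend on $p$, but not on $k$.

\emph{Step 2: rescaling.} Let $k$ be large with $x_2(p)\in G_k$, and write $\ell=\ell_k$ and $\lambda=\lambda_k$. For $q\in B$ set
\[
\hat u(q)=\frac{u(p\,\delta_\ell q)-u(p)}{\ell},\qquad
\bar u(q)=\frac{u^{k+1}(p\,\delta_\ell q)-u(p)}{\ell}.
\]
These maps are bounded and Lipschitz, uniformly in $k$. Let $\alpha,\kappa,\vartheta$ be given by Lemma~\ref{lem:psi}(ii) at $t_0=x_2(p)$, and put $\hat x_1(q)=(x_1(p\,\delta_\ell q)-\alpha)/\ell$. Denoting the components of $\hat u$ by $\hat x_j$ and $\hat y_j$, we have
\begin{equation}\label{eq:x1hat}
\hat x_1=\kappa\hat x_2+\lambda^4\sin\Big(\frac{\hat x_2}{\lambda}+\vartheta\Big)+O(\ell^{1/2})\qquad\text{on }B .
\end{equation}

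Let $\bv$ be a horizontal cycle supported in $B$ with $\|\bv\|_\infty\le1$. Composing its coefficients with the inverse of $q\mapsto p\,\delta_\ell q$ gives a horizontal cycle supported in $B(p,\ell)$, to which we apply Lemma~\ref{lem:cycle}. By \eqref{eq:parts}, constants added to $x$ do not affect the integral. After a change of variables we obtain
\begin{equation}\label{eq:resc}
\Big|\int_B\hat x\cdot\bv\hat y\,\Big|\le\frac{C}{\ell^{N+1}}\int_{B(p,\ell)}d_A\le Ce_k(p).
\end{equation}
Let $R$ be the linear map of $\R^{2n-1}$ that replaces $y_2$ by $y_2+\kappa y_1$ and fixes the other coordinates. Both $R$ and $R^{-1}$ are bounded uniformly in $k$. Inserting \eqref{eq:x1hat} in \eqref{eq:resc}, we get
\[
\cA(R\hat u)\le C\big(e_k(p)+\ell^{1/2}\big).
\]

We next pass from $\hat u$ to $\bar u$. Each term of \eqref{eq:defA} has the form $\int g\,\bv h$, where $g$ and $h$ are $1$-Lipschitz functions of the map. By \eqref{eq:parts},
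\[
\int g\,\bv h-\int\bar g\,\bv\bar h=\int(g-\bar g)\,\bv h-\int(h-\bar h)\,\bv\bar g .
\]
Since $\|\bar u-\hat u\|_\infty\le C\ell$ by \eqref{eq:approx}, it follows that
\begin{equation}\label{eq:Abar}
\cA(R\bar u)\le C\big(e_k(p)+\ell^{1/2}\big).
\end{equation}

\emph{Step 3: conclusion.} Set $P=R\,\nh u^k(p)$. By \eqref{eq:goodp} and the surjectivity of $\nh u(p)$, for large $k$ the map $P$ has a right inverse whose norm is bounded independently of $k$. By \eqref{eq:approx} and the definition of $e_k$,
\begin{equation}\label{eq:Ebar}
\int_B|\nh(R\bar u)-P|^2\le C\big(e_k(p)+\ell^{1/s}\big).
\end{equation}
Lemma~\ref{lem:onescale}, together with \eqref{eq:Abar} and \eqref{eq:Ebar}, now yields
\[
\frac1k=\lambda_k^4\le C\big(e_k(p)+\ell_k^{1/(2s)}\big)
\]
for all large $k$ such that $x_2(p)\in G_k$. The right-hand side is summable in $k$. This contradicts the last condition in \eqref{eq:goodp}.
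\end{proof}

\section{Pure unrectifiability in arbitrary Carnot groups}\label{sec:proof}

We now lift the two examples to a general group.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $\G$ is not commutative, there is a nonzero linear form $\theta$ on $V_2$. The skew form $\omega=\theta([\cdot,\cdot])$ on $V_1$ has rank $2n$ for some $n\ge1$. The subspace $\ker\omega\oplus\ker\theta\oplus V_3\oplus\cdots$ is a graded ideal, and the quotient is the Lie algebra of $\Hb^n$. Thus there is a surjective graded homomorphism $\pi:\G\to\Hb^n$. We fix any such homomorphism, with $n\ge2$ if possible. It is Lipschitz, and its kernel in the first layer has dimension $m-2n$.

Let $\Sigma_n$ be given by Theorem~\ref{thm:H1} if $n=1$ and by Theorem~\ref{thm:Hn} if $n\ge2$. In the second case put $\Gamma_n=\Sigma_n$. We define
\[
\Sigma=\pi^{-1}(\Sigma_n),\qquad\Gamma=\pi^{-1}(\Gamma_n).
\]
Composing local defining functions with $\pi$, we see that $\Sigma$ is a regular hypersurface. If $n\ge2$, it is the zero set of $(x_1-\psi(x_2))\circ\pi$, which is a Euclidean $C^1$ function with nonvanishing horizontal gradient. This gives the last assertion of the theorem.

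We also have $\cH^{Q-1}(\Sigma\setminus\Gamma)=0$. Only the case $n=1$ needs a proof. The part of the preimage of a ball of radius $r\le1$ that lies in a fixed bounded set has an $r$-neighborhood of measure at most $Cr^4$. Hence it is covered by $Cr^{4-Q}$ balls of radius $r$. It follows that $\pi$ pulls back $\cH^3$-negligible sets to $\cH^{Q-1}$-negligible sets.

In each of the three cases, $f$ extends to the closure of $A$, and it maps null sets of $\M$ to $\cH^{Q-1}$-negligible sets. Since $\Gamma$ is a Borel set, inner regularity allows us to assume that $A$ is compact and $f(A)\subset\Gamma$. We must then prove that $\cH^{Q-1}(f(A))=0$.

\emph{Case (a).} By Theorem~\ref{thm:H1} or Theorem~\ref{thm:Hn}, $\nh(\pi\circ f)$ has rank at most $2n-2$ almost everywhere on $A$. Hence $\nh f$ has rank at most
\[
(2n-2)+(m-2n)=m-2 .
\]
The first layer of $\M$ has dimension at least $m-1$, so $\nh f$ has a nontrivial kernel almost everywhere. Lemma~\ref{lem:null} gives the conclusion.

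\emph{Case (c).} Suppose that $f(A)$ has positive measure. As $f$ is bi-Lipschitz, there is a density point $p$ of $A$ such that $f(p)$ is a density point of $f(A)$ for the measure $\cH^{Q-1}$ on $\Sigma$. By the facts recalled in Section~\ref{sec:reg}, as $r\to0$ we have
\[
\delta_{1/r}(p^{-1}A)\to\M,\qquad \delta_{1/r}\big(f(p)^{-1}f(A)\big)\to\W
\]
in the local Hausdorff sense, where $\W$ is a vertical hyperplane. The rescalings of $f$ are uniformly bi-Lipschitz bijections between these sets, and they fix the identity. By the Arzel\`a--Ascoli theorem, a subsequence converges to a bi-Lipschitz bijection $g:\M\to\W$. Then $f\circ g^{-1}$ is a Lipschitz map on $g(A)\subset\W$ with image $f(A)$. This contradicts case (a).

\emph{Case (b).} By \cite{Mag01}, a Lipschitz map from a measurable subset of a Carnot group to a Carnot group is Pansu differentiable almost everywhere. Moreover, the set where the differential is not injective has negligible image, and the set where it is injective is covered, up to a null set, by countably many sets on which the map is bi-Lipschitz. The conclusion thus follows from case (c).
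\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:char}]
In a commutative Carnot group, regular hypersurfaces are locally $C^1$ graphs over hyperplanes, so they are Pauls rectifiable. In a noncommutative one, Theorem~\ref{thm:main} shows that no nonempty relatively open subset of $\Sigma$ is Pauls rectifiable. Let $u$ be a defining function near a point of $\Sigma$. The intersection of $\{u>0\}$ with a small Euclidean ball around that point has finite perimeter, and its essential boundary contains such a subset of $\Sigma$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:codim}]
Let $n'=n-k+1$. The homogeneous subgroup
\[
\G=\{x_j=0\text{ for }n'<j\le n\}\subset\Hb^n
\]
is isomorphic to the Carnot group $\Hb^{n'}\times\R^{k-1}$, which has rank $m=2n-k+1$ and homogeneous dimension $Q=2n+3-k$. The distance of $\Hb^n$ restricts to a homogeneous distance on $\G$. Let $\Sigma=\Sigma_{n'}\times\R^{k-1}\subset\G$ be the hypersurface constructed in the proof of Theorem~\ref{thm:main}. A vertical subgroup of codimension $k$ in $\Hb^n$ has homogeneous dimension $Q-1$ and a first layer of dimension $m-1$. So case (a) of the theorem applies to the restriction of any Lipschitz map to the preimage of $\Sigma$.

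It remains to check that $\Sigma$ is regular in $\Hb^n$. Let $u$ be a local defining function of $\Sigma$ in $\G$. The Whitney extension theorem of \cite{FSSC01} states that a function on a compact subset of $\Hb^n$, satisfying \eqref{eq:taylor} uniformly with a continuous field of linear forms, has a $C^1_H$ extension with that horizontal gradient on the set. Applying it on a small closed ball of $\G$, we extend $u$ to $\Hb^n$. Then $\Sigma$ is locally the zero set of $(u,x_{n'+1},\dots,x_n)$, whose horizontal differential is surjective along $\Sigma$. If $k<n$, then $n'\ge2$ and we may simply take $u=x_1-\psi(x_2)$.
\end{proof}

\section{Appendix}\label{sec:app}

We give here the covering argument that was postponed.

\begin{proof}[Proof of Lemma~\ref{lem:null}]
We embed the target isometrically in $\ell^\infty$, and we extend $f$ to a Lipschitz map $\bar f:\M\to\ell^\infty$. Fix $0<\epsilon<1$. The constants below do not depend on $\epsilon$.

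Since $\nh f$ is bounded, almost all of $A$ can be partitioned into finitely many measurable sets, on each of which $|Tf^1|\le\epsilon$ for a fixed unit vector $T\in H_1$. Lipschitz maps send null sets to $\cH^N$-negligible sets. By inner regularity and the arbitrariness of $\epsilon$, it therefore suffices to prove that
\begin{equation}\label{eq:goal}
\cH^N(f(A'))\le C\epsilon|A'|
\end{equation}
for every compact subset $A'$ of one of these sets.

For almost every $q\in\M$, the curve $t\mapsto\bar f(qe^{tT})$ has metric speed at most $\epsilon$ at almost every $t$ with $qe^{tT}\in A'$. Indeed, on that set of times it coincides with a Lipschitz curve of the target group, whose speed there is $|Tf^1|$. At the other times the speed is at most $C$.

Let $p$ be a density point of $A'$. Choose $C_1$, depending only on $\M$, such that for every $r>0$ the ball $B(p,C_1r)$ contains the $r$-neighborhoods of all segments $\{qe^{tT}:0\le t\le r\}$ with $q\in B(p,3r)$. For all small $r$ we have
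\[
|B(p,C_1r)\setminus A'|\le\epsilon^{N+1}r^N .
\]
Let $q_0$ lie in the closed ball $\overline B(p,r)$. By the right invariance of the Haar measure, the mean over $q\in B(q_0,\epsilon r)$ of the time that the segment from $q$ spends outside $A'$ is at most $C\epsilon r$. So there is $q\in B(q_0,\epsilon r)$ whose segment is mapped by $\bar f$ to a curve of length at most $C\epsilon r$.

The $\epsilon r$-neighborhood of this segment lies in $B(p,C_1r)$, and it is mapped into the ball of center $\bar f(q_0)$ and radius $C_2\epsilon r$, for some constant $C_2$. It contains at least $1/(C\epsilon)$ disjoint balls of radius $\epsilon r$, so its measure is at least $\epsilon^{N-1}r^N/C$. Consequently, a $3C_2\epsilon r$-separated subset of $\bar f(\overline B(p,r))$ has at most $C\epsilon^{1-N}$ points. Thus $\bar f(\overline B(p,r))$ is covered by $C\epsilon^{1-N}$ balls of radius $3C_2\epsilon r$, and the sum of the $N$-th powers of their diameters is at most $C\epsilon r^N$.

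By Vitali's theorem, almost all of $A'$ is covered by disjoint balls $\overline B(p,r)$ of this kind, with arbitrarily small radii and with total measure arbitrarily close to $|A'|$. Summing over them gives \eqref{eq:goal}.
\end{proof}

\end{document}
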